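\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[boxruled]{algorithm2e}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ev}{ev}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Low-error affine extractors from quadratic rank-metric codes}
\author{Claude}
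\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An affine extractor is a map on $\F_2^n$ whose value is almost uniformly distributed on every affine subspace of dimension $k$. The known explicit constructions with negligible error need $k$ to be almost linear in $n$. In this paper, we construct explicit affine extractors with error $\varepsilon$ for dimension $\sqrt n\,\log^{O(1)}(n/\varepsilon)$, and we extract all but this many bits. In particular, the error is $2^{-n^{\Omega(1)}}$ for $k=n^{1/2+\delta}$ and any fixed $\delta>0$. To do so, we write down few quadratic forms in the Galois conjugates of a single linear form, and use a Moore matrix to show that they keep a large rank on every subspace of dimension $k$. Along a common isotropic subspace these forms become affine, and this splits an affine source into two independent parts. One part supplies a seed with which we extract from the other.
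\end{abstract}

\maketitle

\section{Introduction}

An affine extractor for dimension $k$ with error $\varepsilon$ is a map $\F_2^n\to\F_2^m$ that sends the uniform distribution on any affine subspace of dimension at least $k$ to a distribution within statistical distance $\varepsilon$ of uniform. A random map has this property as soon as $k\geq m+O(\log(n/\varepsilon))$. Finding such maps \emph{explicitly}, that is, computable in polynomial time, is one of the basic problems of randomness extraction. The size of the error matters: it must be negligible, meaning $n^{-\omega(1)}$, for cryptographic use, and it governs the strength of the average-case lower bounds that an extractor yields.

The simplest example is a quadratic form. Let $n$ be even and take
\[
f=x_1x_2+x_3x_4+\ldots+x_{n-1}x_n.
\]
Its polar form $f(x+y)+f(x)+f(y)$ has rank $n$, so it has rank at least $2k-n$ on any subspace of dimension $k$. Hence $f$ has bias at most $2^{-(k-n/2)}$ on every affine subspace of this dimension. This is useful only for $k>n/2$.
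\bigskip

Two lines of work go beyond this example. In the first, the error is exponentially small. Bourgain \cite{Bou07} reached $k=\delta n$ for every fixed $\delta>0$, with error $2^{-\Omega(n)}$. Yehudayoff \cite{Yeh11} and Li \cite{Li11} reached $k$ of order $n/\sqrt{\log\log n}$, with error $2^{-n^{\Omega(1)}}$, and Li and Zhong \cite{LZ24} reached $k=n/(\log\log n)^{1-o(1)}$. In the second line, the dimension is small but the error is not negligible. Li \cite{Li16} reached $k=\log^{O(1)}n$ with error $n^{-\Omega(1)}$. For constant error this was improved by Chattopadhyay, Goodman and Liao \cite{CGL21}, and then to $k=O(\log n)$ by Li \cite{Li23}.

More is known for related questions. There are explicit dispersers, which only have to be nonconstant, for $k=O(n^{4/5})$ \cite{BK12} and for $k=n^{o(1)}$ \cite{Sha11}. There are low-error extractors for subspaces spanned by vectors of low weight \cite{Rao09}, and for every $k\geq1$ over large fields \cite{GR08}. Recent work on rank extractors and condensers over small fields \cite{GRSZ26,CDG26} concerns families of linear maps, and choosing a member of the family requires a random seed. To our knowledge, it has remained open whether there is an explicit affine extractor over $\F_2$ with negligible error for $k=n^{1-c}$, for any $c>0$ and even with one output bit.
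\medskip

The goal of this paper is to solve this problem, for every $c<1/2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For all $n\geq 2$, $m\geq1$ and $0<\varepsilon\leq1/2$ such that
\[
k:=m+\sqrt n\,\log^C(n/\varepsilon)\leq n,
\]
there is an affine extractor $\Ext\colon\F_2^n\to\F_2^m$ for dimension $k$ with error $\varepsilon$. It is computed by a single deterministic algorithm in time polynomial in $n$.
\end{theorem}

Thus, for $k\geq n^{1/2+\delta}$ we extract $(1-o(1))k$ bits with error $2^{-n^{\Omega(\delta)}}$, and negligible error is already reached for $k=\sqrt n\log^{O(1)}n$. We do not reach dimensions below $\sqrt n$; see Section~\ref{sec:other}.

Our construction resembles one of Bik and Neri \cite{BN23}. They define codes of homogeneous polynomials through products of the conjugates $\alpha,\sigma(\alpha),\sigma^2(\alpha),\ldots$ of a linear form over a cyclic extension. Since Moore matrices are invertible, consecutive conjugates stay independent on every subspace defined over the base field, and this forces their codewords to involve many variables. We also use a Moore matrix, to obtain quadratic forms, roughly $n/k$ in number, whose rank stays large \emph{after restriction to an arbitrary subspace of dimension $k$}; see Theorem~\ref{thm:rank}. For the extension that we use, the Moore determinant is the folded Wronskian, and we count its zeros as Guruswami and Kopparty do \cite{GK16}; see also \cite{FG15}.

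The main new step is the use that we make of these forms. A linear map that is nonzero on every subspace of dimension $k$ has more than $n-k$ output bits, so conditioning on its value may leave no randomness in the source. Our quadratic map $Y$ is much shorter. We write the source as a sum $X'+v$ of independent variables, where $v$ ranges over a small subspace on which all the polar forms vanish. Then $v\mapsto Y(X'+v)$ is an affine map with a short description. After conditioning on this map, $Y$ is an affine function of $v$ alone, of large rank, while $X'$ keeps at least half of its entropy; see Theorem~\ref{thm:split}. The restriction of low-degree polynomials to subspaces on which they simplify was studied by Cohen and Tal \cite{CT15}, and conditioning on a short table of values of a function on a sumset appears in \cite{CL16}.

The remaining steps adapt known tools. These are Trevisan's extractor \cite{Tre01,RRV02}, correlation breakers \cite{Coh16,CGL16,Li16}, the lightest bin protocol \cite{Fei99,Li13} used as a condenser as in \cite{BCDT19}, hashing with a short seed \cite{SZ99}, and the recycling of an extractor's output as a seed \cite{GR08,Sha08}. We prove the versions that we need, since they are short in our setting. We make no attempt to optimize $C$.

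\subsection*{Outline}
Section~\ref{sec:prelim} collects the seeded linear maps that we use. In Section~\ref{sec:forms}, we construct the quadratic forms, bound their rank and split an affine source with them. In Section~\ref{sec:seed}, we compute a seed from many affine rows. In Section~\ref{sec:extractor}, we assemble the extractor and prove Theorem~\ref{thm:main}. Finally, Section~\ref{sec:other} gives a consequence for parity decision trees and discusses smaller dimensions.

\section{Affine sources and seeded linear maps}\label{sec:prelim}

Throughout, $\F=\F_2$ and $\log$ is the logarithm to base $2$. Every finite extension of $\F$ comes with a fixed basis, so that its elements are bit strings. The extension of degree $D$ can be constructed deterministically in time polynomial in $D$ \cite{Sho90}. We identify $x\in\F^n$ with the polynomial $x(z)=x_0+x_1z+\ldots+x_{n-1}z^{n-1}$. The \textbf{distance} between two random variables is the total variation distance between their distributions, and the \textbf{density} of a subset of a finite set is its relative size.

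\begin{definition}
A map $E\colon\F^n\to\F^m$ is a \textbf{$(k,\varepsilon)$-affine extractor} if, for every affine subspace $S\subseteq\F^n$ with $\dim S\geq k$ and $X$ uniform on $S$, the distance of $E(X)$ from uniform is at most $\varepsilon$.
\end{definition}

When $k$ is an integer it suffices to consider $\dim S=k$, because a larger affine subspace is a disjoint union of such subspaces. We will often use that a surjective affine map sends the uniform distribution to the uniform distribution.

Our first family of linear maps applies to subspaces of small codimension. Let $\K$ be a finite extension of $\F$ and write $\K[z]_{<N}$ for the polynomials of degree less than $N$.

\begin{lemma}\label{lem:eval}
Let $W\subseteq(\K[z]_{<N})^M$ be an $\F$-subspace of codimension at most $u<N$. Then the evaluation map $W\to\K^M$, $P\mapsto P(\alpha)$, is surjective for all but at most $u$ elements $\alpha\in\K$.
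\end{lemma}
\begin{proof}
Suppose that it is not surjective at distinct $\alpha_0,\ldots,\alpha_u$. Then there are nonzero $\F$-linear forms $\varphi_i\colon\K^M\to\F$ such that $P\mapsto\varphi_i(P(\alpha_i))$ vanishes on $W$. Since $u+1\leq N$, the values $P(\alpha_0),\ldots,P(\alpha_u)$ can be prescribed freely by interpolation. So these $u+1$ forms are linearly independent, which contradicts the bound on the codimension.
\end{proof}

The second family applies to arbitrary subspaces. It is Trevisan's extractor \cite{Tre01}, with the weak designs of Raz, Reingold and Vadhan \cite{RRV02}.

\begin{lemma}\label{lem:trevisan}
Let $n',m',w\geq1$ and $\rho\geq2$ be integers. Put $\ell=4w+2\lceil\log n'\rceil$ and $d=\ell\lceil\ell/\ln\rho\rceil$. There are linear maps $T_y\colon\F^{n'}\to\F^{m'}$, for $y\in\F^d$, such that for every subspace $W$ with $\dim W\geq\rho m'+w$, the set of $y$ with $T_y(W)\neq\F^{m'}$ has density at most $2m'2^{-w}$. The map $T_y$ is computable in time polynomial in $n',m',d$.
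\end{lemma}
\begin{proof}
View $\eta\in\F^\ell$ as a pair $(\alpha,c)$ of elements of the field of order $2^{\ell/2}$, and put $\varphi_\eta(x)=\Tr(c\,x(\alpha))$. Let $W'\subseteq\F^{n'}$ have dimension $w$. A uniform $\alpha$ is a root of a nonzero element of $W'$ with probability at most $2^wn'2^{-\ell/2}\leq2^{-w}$. For any other $\alpha$, evaluation is injective on $W'$, so $\varphi_\eta$ vanishes on $W'$ for a fraction $2^{-w}$ of the $c$. Hence $\varphi_\eta$ vanishes on $W'$ with probability at most $2^{1-w}$.

Divide $\{1,\ldots,d\}$ into $\ell$ blocks of size $B=\lceil\ell/\ln\rho\rceil$. We choose sets $S_1,\ldots,S_{m'}$ in turn, each with one element in every block, such that
\[
\sum_{j<i}2^{|S_i\cap S_j|}\leq\rho m'\quad\text{for all }i.
\]
For a random $S_i$, each term has expectation $(1+1/B)^\ell\leq\rho$. So a suitable $S_i$ is found block by block, by the method of conditional expectations. Let the $i$th coordinate of $T_y$ be $\varphi_{y|S_i}$.

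Fix $i$ and the bits of $y$ outside $S_i$. As $y|S_i$ varies, the forms $\varphi_{y|S_j}$ with $j<i$ range over a set of at most $\rho m'$ forms. Their common kernel in $W$ has dimension at least $w$. With probability at least $1-2^{1-w}$, the form $\varphi_{y|S_i}$ is nonzero on this kernel, and then its restriction to $W$ is not a combination of the earlier coordinates. A union bound over $i$ gives the lemma.
\end{proof}

\begin{corollary}\label{cor:all}
Let $1\leq m\leq n$, $0<\delta\leq1/2$ and $w=\lceil\log(2n/\delta)\rceil$. There are linear maps $T'_y\colon\F^n\to\F^m$, indexed by $y\in\F^{d'}$ with $d'=O(\log^3(n/\delta))$, such that for every subspace $W$ with $\dim W\geq m+w+1$, the set of $y$ with $T'_y(W)\neq\F^m$ has density at most $\delta$. They are computable in time polynomial in $n$ and $d'$.
\end{corollary}
\begin{proof}
Obtain the first $\lceil m/2\rceil$ coordinates from Lemma~\ref{lem:trevisan} with $\rho=2$. If they are surjective on $W$, their kernel in $W$ has dimension at least $\lfloor m/2\rfloor+w+1$. Repeat this for the remaining $\lfloor m/2\rfloor$ coordinates, with an independent seed and with this kernel in place of $W$. There are at most $1+\log m$ rounds, each using $O(\log^2(n/\delta))$ bits. The failure probabilities add up to at most $2m2^{-w}\leq\delta$.
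\end{proof}

The third family applies to arbitrary large sets, and it is a form of the leftover hash lemma \cite{SZ99}. Let $\M$ be the field of order $2^D$ and let $\lambda\leq D$. For $\xi=(\alpha,c)\in\M^2$, let $H_\xi\colon\F^n\to\F^\lambda$ be the linear map sending $x$ to the first $\lambda$ bits of $c\,x(\alpha)$.

\begin{lemma}\label{lem:hash}
Let $X$ be uniform on a set $\Sigma\subseteq\F^n$ with $|\Sigma|\geq2^D$. There is a set $\B\subseteq\M^2$ of density at most $2^{-D/2}$ such that, for $\xi\notin\B$, the distance of $H_\xi(X)$ from uniform is at most $\big(2^{\lambda}(n+1)2^{-D/2}\big)^{1/2}$.
\end{lemma}
\begin{proof}
For $x\neq x'$ and uniform $\xi$, we have $H_\xi(x)=H_\xi(x')$ with probability at most $n2^{-D}+2^{-\lambda}$. Let $\pi_\xi$ be the distribution of $H_\xi(X)$. Computing the collision probability gives
\[
\EE_\xi\sum_{y\in\F^\lambda}\big(\pi_\xi(y)-2^{-\lambda}\big)^2\leq|\Sigma|^{-1}+n2^{-D}\leq(n+1)2^{-D}.
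\]
The statement follows from Markov's inequality and the Cauchy--Schwarz inequality.
\end{proof}

\section{Construction of forms with large rank on every subspace}\label{sec:forms}

In this section we construct our quadratic map. Fix integers $\mu\geq2$ and $R$ with $4\mu\leq R$ and $4R\leq n$. Let $A$ be the power of two with $256n/R\leq A<512n/R$. Put $e=\lceil\log n\rceil+11$, let $\LL$ be the field of order $2^e$, and let $\gamma$ be a generator of $\LL^*$. Its order $2^e-1$ exceeds both $n$ and $2RA$.

The automorphism $\sigma\colon z\mapsto\gamma z$ generates the Galois group of the cyclic extension $\LL(z)/\LL(z^{2^e-1})$. The linear form $x\mapsto x(z)$ has the conjugates $x\mapsto x(\gamma^iz)$. We multiply consecutive conjugates and specialize $z$. For $0\leq a<A$ and $0\leq l<\mu$, define
\[
q_{a,l}(x):=\sum_{i=0}^{R-1}\gamma^{il}\,x(\gamma^{2Ra+2i})\,x(\gamma^{2Ra+2i+1}).
\]
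This is a quadratic form on $\LL^n$. For $c\in\LL^\mu$, put $q_{a,c}:=\sum_lc_lq_{a,l}$ and let
\[
\beta_{a,c}(x,y):=q_{a,c}(x+y)+q_{a,c}(x)+q_{a,c}(y)
\]
be its polar form, which is $\LL$-bilinear and alternating. Restricting to $\F^n$, we get the maps
\[
Y_a:=(q_{a,0},\ldots,q_{a,\mu-1})\colon\F^n\to\LL^\mu,\qquad Y:=(Y_0,\ldots,Y_{A-1})\colon\F^n\to\F^t,
\]
where $t:=A\mu e$. The map $\beta(x,y):=Y(x+y)+Y(x)+Y(y)$ is $\F$-bilinear and alternating.

\subsection{Minimum rank}

For a subspace $V\subseteq\F^n$, write $V_\LL\subseteq\LL^n$ for its $\LL$-span. We call an index $a$ \textbf{good for $V$} if $\beta_{a,c}$ has rank at least $R$ on $V_\LL$ for every nonzero $c\in\LL^\mu$. In other words, the restrictions of these forms to $V_\LL$ make up a rank-metric code of dimension $\mu$ and minimum distance at least $R$.

\begin{theorem}\label{thm:rank}
If $\dim V=4R$, then at least $31A/32$ indices are good for $V$.
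\end{theorem}

The proof rests on two lemmas. Let $f_1,\ldots,f_{4R}$ be a basis of $V$, chosen so that the polynomials $f_j(z)$ have distinct degrees.

\begin{lemma}\label{lem:moore}
The Moore determinant $\Delta(z):=\det\big(\sigma^i(f_j)\big)_{0\leq i<4R,\,1\leq j\leq4R}$ is a nonzero polynomial of degree less than $4Rn$.
\end{lemma}
\begin{proof}
The $f_j$ are independent over the fixed field of $\sigma$, so this is the invertibility of Moore matrices that is used in \cite{BN23}. Here one can also see it directly. The coefficient of $z^{\sum_j\deg f_j}$ in $\Delta$ is the Vandermonde determinant of the distinct elements $\gamma^{\deg f_j}$.
\end{proof}

Define $\ev_a\colon\LL^n\to\LL^{2R}$ by $\ev_a(x)=(x(\gamma^{2Ra+i}))_{0\leq i<2R}$, and let $\kappa_a$ be the codimension of $\ev_a(V_\LL)$ in $\LL^{2R}$. The next lemma is the zero count of \cite{GK16}.

\begin{lemma}\label{lem:defect}
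We have $\kappa_0+\ldots+\kappa_{A-1}\leq2n$.
\end{lemma}
\begin{proof}
Let $0\leq u<2R$ and evaluate the Moore matrix at $z_0=\gamma^{2Ra-u}$. Its rows $u,\ldots,u+2R-1$ then form the matrix of $\ev_a$ on $V_\LL$, so they satisfy $\kappa_a$ independent linear relations. After a constant invertible row operation, $\kappa_a$ rows are divisible by $z-z_0$. Thus $\Delta$ vanishes to order at least $\kappa_a$ at $z_0$. The $2RA$ points $z_0$ are distinct, and Lemma~\ref{lem:moore} gives $2R\sum_a\kappa_a\leq4Rn$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
By Lemma~\ref{lem:defect}, at most $8n/R\leq A/32$ indices have $\kappa_a>R/4$. Let $a$ be any other index and let $c\neq0$. The form $q_{a,c}$ is the pullback under $\ev_a$ of
\[
\sum_{i=0}^{R-1}c(\gamma^i)\,y_{2i}y_{2i+1},\qquad c(z):=\sum_lc_lz^l.
\]
Fewer than $\mu$ of the coefficients $c(\gamma^i)$ vanish, so the polar form of the latter has rank at least $2(R-\mu)$. Restriction to a subspace of codimension $\kappa_a$ lowers the rank by at most $2\kappa_a$. Hence $\beta_{a,c}$ has rank at least $2R-2\mu-R/2\geq R$ on $V_\LL$.
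\end{proof}

\subsection{Splitting an affine source}

Let $U\subseteq\F^n$ be a subspace on which $\beta$ vanishes. Then $Y$ is linear on $U$, and for every $x\in\F^n$ the map
\[
F_x\colon U\to\F^t,\qquad v\mapsto Y(x+v)=Y(x)+Y(v)+\beta(v,x)
\]
is affine. We write $F_{x,a}\colon U\to\LL^\mu$ for its $a$th component.

\begin{example}
Take the single form $Y=x_1x_2+\ldots+x_{n-1}x_n$ and let $U$ be spanned by the first $p$ basis vectors of odd index. Then $F_x(v)=Y(x)+v_1x_2+\ldots+v_{2p-1}x_{2p}$. For uniform $x$, this map is nonconstant with probability $1-2^{-p}$, and it reveals only $p+1$ bits about $x$. Given $F_x$, the value $Y(x+v)$ is a function of $v$ alone.
\end{example}

The following theorem shows that our map $Y$ behaves like this on every affine source.

\begin{theorem}\label{thm:split}
Assume that $R\geq64e\mu\sqrt n$ and put $k=4R$. Let $S\subseteq\F^n$ be an affine subspace of dimension $k$ with direction $V$, and let $X'$ be uniform on $S$. There is a subspace $U\subseteq V$ on which $\beta$ vanishes such that, with probability at least $1-2^{-\mu}-2^{-3k/8}$, the map $F=F_{X'}$ has the following properties.
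\begin{enumerate}
\item For at least $31A/32$ indices $a$, the image of the $a$th component of $F$ has dimension at least $\mu$ over $\F$.
\item The set $\Sigma_F:=\{x\in S\mid F_x=F\}$ has at least $2^{k/2}$ elements.
\end{enumerate}
\end{theorem}

Put $p=2e\mu$. The assumption on $R$ gives
\begin{equation}\label{eq:pt}
pt=2e^2\mu^2A<\frac{1024e^2\mu^2n}{R}\leq\frac R4.
\end{equation}
We first construct the subspace $U$.

\begin{lemma}\label{lem:isotropic}
There are $v_1,\ldots,v_p\in V$ with $\beta(v_i,v_j)=0$ for all $i,j$ such that, for every good $a$ and every nonzero $c\in\LL^\mu$, the linear forms $\beta_{a,c}(v_i,\cdot)$ on $V_\LL$ are linearly independent over $\LL$.
\end{lemma}
\begin{proof}
Choose the vectors in turn, with $v_i$ uniform in
\[
W_i:=\{x\in V\mid\beta(v_j,x)=0\text{ for all }j<i\}.
\]
Since $\beta$ is alternating, the first requirement holds. The codimension of $W_i$ in $V$ is at most $pt$.

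Fix a good $a$, a nonzero $c$ and an index $i$, and write $\varphi(v)=\beta_{a,c}(v,\cdot)$. The $\LL$-span of $\varphi(V)$ has dimension at least $R$, so that of $\varphi(W_i)$ has dimension at least $R-pt$. Modulo the $\LL$-span of $\varphi(v_1),\ldots,\varphi(v_{i-1})$, it has dimension at least $R-pt-p\geq R/2$ by \eqref{eq:pt}. The induced $\F$-linear map from $W_i$ to this quotient therefore has rank at least $R/2$. So $\varphi(v_i)$ depends on the earlier forms with probability at most $2^{-R/2}$.

The number of triples $(a,c,i)$ is at most $A2^{e\mu}p\leq2^{A+e\mu+p}\leq2^{pt}\leq2^{R/4}$. Hence, with positive probability, none of these events occurs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Let $U$ be spanned by the vectors of Lemma~\ref{lem:isotropic}. Let $a$ be good and suppose that the image of $F_{X',a}$ has dimension less than $\mu$ over $\F$. Then the image of its linear part lies in an $\LL$-hyperplane of $\LL^\mu$. So for some nonzero $c\in\LL^\mu$ we have
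\begin{equation}\label{eq:event}
\beta_{a,c}(v_i,X')=q_{a,c}(v_i)\qquad\text{for }i=1,\ldots,p.
\end{equation}
For fixed $a$ and $c$, the image of the map $V\to\LL^p$, $x\mapsto(\beta_{a,c}(v_i,x))_i$, spans $\LL^p$ over $\LL$. This map thus has rank at least $p$ over $\F$, and \eqref{eq:event} has probability at most $2^{-p}$. By Theorem~\ref{thm:rank} and a union bound over $a$ and $c$, property (1) fails with probability at most $A2^{e\mu-p}\leq2^{e-e\mu}\leq2^{-\mu}$.

There are at most $2^{t(p+1)}\leq2^{R/2}=2^{k/8}$ affine maps $U\to\F^t$. The sets $\Sigma_F$ with fewer than $2^{k/2}$ elements therefore cover at most $2^{5k/8}$ points of $S$. So property (2) fails with probability at most $2^{-3k/8}$.
\end{proof}

\section{A seed from many affine rows}\label{sec:seed}

In this section we are given many affine functions of a uniform variable, which we call rows. Most of the rows are uniform, but they may be correlated in any way. From them we compute a seed that is very unlikely to fall into any fixed small set.

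Let $\lambda$ be a large integer. Put
\[
g=\lambda^2,\qquad h=2\lambda^2,\qquad s=\lambda^5,
\]
let $r$ be the power of two with $2^{13}h\leq r<2^{14}h$, and put
\[
M=rs+2,\qquad N=grs(M+2)+1,\qquad b=sMN.
\]
Then $M=O(\lambda^7)$, $N=O(\lambda^{16})$ and $b=O(\lambda^{28})$. Let $\K$ be the field of order $2^s$. We identify $\F^b$ with $(\K[z]_{<N})^M$.

\begin{theorem}\label{thm:seed}
Let $\lambda$ be sufficiently large and let $J$ be a power of two with $r\leq J\leq2^g$. There is a map $\Xi\colon(\F^b)^J\to\K^r$, computable in time polynomial in $J$ and $\lambda$, with the following property. Let $v$ be uniform on a finite affine space $\mathcal A$ over $\F$, and let $P_0,\ldots,P_{J-1}\colon\mathcal A\to\F^b$ be affine maps, at least $15J/16$ of which are surjective. Then every set $\B\subseteq\K^r$ of density at most $2^{-rs/4}$ satisfies
\[
\Pr\big[\Xi(P_0(v),\ldots,P_{J-1}(v))\in\B\big]\leq2^{1-\lambda^2}.
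\]
\end{theorem}

We construct $\Xi$ in two steps. First we make any $r$ of the surjective rows almost independent, and then we select at most $r$ rows.

\subsection{Breaking correlations}

The following is a one-sided version of the flip-flop construction of \cite{Coh16,CGL16}. For $Q=(Q_0,\ldots,Q_{M-1})\in\K^M$, put
\[
\psi_0(Q):=Q_0,\qquad\psi_1(Q):=\sum_{l=1}^{M-1}Q_l\,Q_0^{\,l-1}.
\]
Write an index $0\leq j<J$ in binary as $j_1\cdots j_g$, with the most significant bit first. Given $P\in(\K[z]_{<N})^M$, define
\[
Q^{(0)}:=P(0),\qquad\alpha^{(\tau)}:=\psi_{j_\tau}(Q^{(\tau-1)}),\qquad Q^{(\tau)}:=P(\alpha^{(\tau)})\qquad(\tau=1,\ldots,g),
\]
and let $\Br_j(P)\in\K$ be the first coordinate of $Q^{(g)}$. In the setting of Theorem~\ref{thm:seed}, we put $Z_j:=\Br_j(P_j(v))$ and we let $G$ be the set of $j$ for which $P_j$ is surjective.

\begin{proposition}\label{prop:break}
Let $I\subseteq G$ with $|I|\leq r$. Then the distance of $(Z_i)_{i\in I}$ from uniform is at most $\delta_0:=2rgN2^{-s}$.
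\end{proposition}
\begin{proof}
Let $j=\max I$. We show that replacing $Z_j$ by an independent uniform element of $\K$ changes the joint distribution by at most $2gN2^{-s}$. The proposition then follows by induction on $|I|$.

Write $Q_i^{(\tau)}$ and $\alpha_i^{(\tau)}$ for the values computed from the row $i$, viewed as functions on $\mathcal A$. Let $D_\tau$ be the set of $i\in I$ whose first $\tau$ bits differ from those of $j$. Since $j$ is maximal, $i\in I\setminus D_{\tau-1}$ implies $i_\tau\leq j_\tau$.

We reveal information about $v$ step by step. In each step we choose functions that are affine on the current affine subspace, reveal their values at $v$, and pass to the fiber containing $v$. Given what has been revealed, $v$ is uniform on the current subspace. Moreover, the direction of the new subspace does not depend on the values revealed in that step. We maintain the following property of the subspace $\mathcal A_\tau$ reached after round $\tau$.
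\begin{itemize}
\item[$(*)$] The codimension of $\mathcal A_\tau$ in $\mathcal A$ is at most $\tau rs(M+2)$. On $\mathcal A_\tau$, the maps $Q_i^{(\tau)}$ are affine for $i\in I$, they are constant for $i\in D_\tau$, and $Q_j^{(\tau)}$ is surjective.
\end{itemize}
This holds for $\mathcal A_0=\mathcal A$. Assume that it holds after round $\tau-1$. Round $\tau$ has two steps.

\emph{Step 1.} We reach a subspace on which $\alpha_i^{(\tau)}$ is affine for $i\in I$, constant for $i\in D_\tau$, and surjective for $i=j$. If $j_\tau=0$, then $D_\tau=D_{\tau-1}$ and $i_\tau=0$ for $i\in I\setminus D_\tau$, so $\mathcal A_{\tau-1}$ is already such a subspace.

If $j_\tau=1$, we reveal the first coordinate of $Q_i^{(\tau-1)}$ for all $i\in I$, which takes at most $rs$ bits. On the fiber, every $\alpha_i^{(\tau)}$ is affine. It is constant if $i\in D_{\tau-1}$ or $i_\tau=0$, that is, if $i\in D_\tau$. The linear part of the last $M-1$ coordinates of $Q_j^{(\tau-1)}$ maps the direction of the fiber onto a subspace of $\K^{M-1}=\K[z]_{<M-1}$ of codimension at most $rs<M-1$. This subspace does not depend on the revealed values, and the first coordinate of $Q_j^{(\tau-1)}$ is uniform. By Lemma~\ref{lem:eval}, the map $\alpha_j^{(\tau)}$ is surjective on the fiber, except with probability at most $rs2^{-s}$.

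\emph{Step 2.} On the current subspace, $Q_i^{(\tau)}$ is affine for $i\in D_\tau$, because $\alpha_i^{(\tau)}$ is constant. In a single step, we reveal these $Q_i^{(\tau)}$ together with $\alpha_i^{(\tau)}$ for all $i\in I$. This takes at most $rs(M+1)$ bits, and the fiber is $\mathcal A_\tau$. It has the required codimension, which is less than $N$. On it, all the $Q_i^{(\tau)}$ are affine, and those with $i\in D_\tau$ are constant. The linear part of $P_j$ maps the direction of $\mathcal A_\tau$ onto a subspace of codimension less than $N$. Again this subspace does not depend on the values revealed in this step, and $\alpha_j^{(\tau)}$ is uniform. By Lemma~\ref{lem:eval}, the map $Q_j^{(\tau)}$ is surjective on $\mathcal A_\tau$, except with probability at most $N2^{-s}$.

So $(*)$ holds after round $g$ with probability at least $1-2gN2^{-s}$. Since $D_g=I\setminus\{j\}$, in that case the $Z_i$ with $i\neq j$ are constant on $\mathcal A_g$ and $Z_j$ is uniform on it.
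\end{proof}

\subsection{Selecting rows}

We now use Feige's lightest bin \cite{Fei99}. There are $J/r$ bins, and the index $j$ is placed in the bin given by the first $\log(J/r)$ bits of $Z_j$. Take the first bin with the fewest indices. It contains at most $r$ of them. We define $\Xi\in\K^r$ to be the list of the $Z_j$ with $j$ in this bin, in increasing order of $j$ and padded with zeros.

\begin{lemma}\label{lem:bins}
Every bin contains at least $7r/8$ indices from $G$, except with probability at most $J(2^{-h}+2J^h\delta_0)$.
\end{lemma}
\begin{proof}
Fix a bin and let $L$ be the number of indices from $G$ in it. If the $Z_j$ with $j\in G$ were independent and uniform, then $L$ would have mean $\nu=|G|r/J\in[15r/16,r]$, and Lemma~\ref{lem:moment} would give $\EE(L-\nu)^h\leq(8hr)^{h/2}$. Now $(L-\nu)^h$ expands into at most $J^h$ products of centered indicators. Each product has absolute value at most $1$ and depends on at most $h\leq r$ of the $Z_j$. So by Proposition~\ref{prop:break}, for the true distribution we have
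\[
\EE(L-\nu)^h\leq(8hr)^{h/2}+2J^h\delta_0.
\]
If $L<7r/8$, then $|L-\nu|>r/16$. By Markov's inequality, this has probability at most
\[
(2^{11}h/r)^{h/2}+2J^h\delta_0\leq2^{-h}+2J^h\delta_0.
\]
A union bound over the bins completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:seed}]
Suppose that every bin contains at least $7r/8$ indices from $G$ and that $\Xi\in\B$. Then there are $7r/8$ positions in $\{1,\ldots,r\}$, and distinct indices $j\in G$ assigned to them, such that the tuple of these $Z_j$ lies in the projection of $\B$ to these positions. There are at most $(2J)^r$ ways to choose the positions and the indices.

Fix one choice. Since $|\B|\leq2^{3rs/4}$, the projection has density at most $2^{-rs/8}$ in $\K^{7r/8}$. By Proposition~\ref{prop:break}, the tuple lies in it with probability at most $2^{-rs/8}+\delta_0$. Together with Lemma~\ref{lem:bins}, this gives
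\[
\Pr[\Xi\in\B]\leq J2^{-h}+2J^{h+1}\delta_0+(2J)^r\big(2^{-rs/8}+\delta_0\big).
\]
The first term is at most $2^{g-h}=2^{-\lambda^2}$. The other terms add up to at most $2^{O(\lambda^4)-\lambda^5}$, which is less than $2^{-\lambda^2}$ for large $\lambda$.
\end{proof}

\section{The extractor}\label{sec:extractor}

In this section we combine the previous results. Let $\lambda\geq\log n$ be a large integer with $\lambda^{58}\sqrt n\leq n$, and keep the parameters of Section~\ref{sec:seed}. In Section~\ref{sec:forms}, take
\[
\mu=2b^2,\qquad R=\lceil64e\mu\sqrt n\,\rceil.
\]
As $e=O(\lambda)$ and $\mu=O(\lambda^{56})$, we have $4R\leq\lambda^{58}\sqrt n\leq n$ for large $\lambda$.

Let $T_y\colon\LL^\mu=\F^{e\mu}\to\F^b$, for $y\in\F^d$, be the maps of Lemma~\ref{lem:trevisan} with $m'=\rho=b$ and $w=\lceil\log(64b)\rceil$. Then $\rho m'+w\leq\mu$, so a fraction at least $31/32$ of these maps is surjective on any given subspace of dimension at least $\mu$. Here $\ell=O(\log\lambda)$ and $\ln\rho\geq\ln\lambda$, so $d=O(\log\lambda)$. Also $2^d\geq b\geq r$. The number $J:=A2^d$ is therefore a power of two with
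\[
r\leq J\leq n\lambda^{O(1)}\leq2^g.
\]
Finally, put $D=rs/2$ and identify $\K^r$ with $\M^2$, so that elements of $\K^r$ are seeds for the maps $H_\xi$ of Lemma~\ref{lem:hash}. The extractor is given in Algorithm~\ref{alg}.

\begin{algorithm}[ht]
\KwData{$x\in\F^n$}
\KwResult{$E_\lambda(x)\in\F^\lambda$}
Compute $Y_0(x),\ldots,Y_{A-1}(x)$\;
\For{$0\leq a<A$ and $y\in\F^d$}{
 $P_{a,y}:=T_y(Y_a(x))$\;
}
Number the rows $P_{a,y}$ as $P_0,\ldots,P_{J-1}$\;
$\xi:=\Xi(P_0,\ldots,P_{J-1})$\;
\Return{$H_\xi(x)$}
\caption{The affine extractor $E_\lambda$}\label{alg}
\end{algorithm}

\subsection{Error}

\begin{theorem}\label{thm:base}
There is a constant $\lambda_0$ such that, if $\lambda\geq\max\{\lambda_0,\log n\}$ and $\lambda^{58}\sqrt n\leq n$, then $E_\lambda$ is a $(\lambda^{58}\sqrt n,\,2^{-2\lambda})$-affine extractor.
\end{theorem}
\begin{proof}
It suffices to consider an affine subspace $S$ of dimension $k=4R$. Let $U$ be as in Theorem~\ref{thm:split}. Let $X'$ and $v$ be independent and uniform on $S$ and $U$, respectively. Then $X:=X'+v$ is uniform on $S$.

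Condition on $F_{X'}=F$, for a map $F$ with the properties (1) and (2) of Theorem~\ref{thm:split}. Now $X'$ is uniform on $\Sigma_F$, the vector $v$ is uniform on $U$, and the two are still independent. Moreover, $Y(X)=F(v)$. So the rows $P_{a,y}$ are affine functions of $v$ alone, and the seed $\xi=\xi(v)$ is a function of $v$ alone. By (1) and the choice of the $T_y$, a fraction at least $(31/32)^2>15/16$ of the rows is surjective.

By (2), we have $|\Sigma_F|\geq2^{k/2}\geq2^D$. Let $\B$ be the set that Lemma~\ref{lem:hash} gives for $\Sigma_F$. It depends only on $F$, and it has density at most $2^{-D/2}=2^{-rs/4}$. By Theorem~\ref{thm:seed}, we have $\xi(v)\in\B$ with probability at most $2^{1-\lambda^2}$. Fix any $v$ with $\xi(v)\notin\B$. By linearity,
\[
E_\lambda(X)=H_{\xi(v)}(X')+H_{\xi(v)}(v),
\]
and the second term is a constant. Since $n\leq2^\lambda$ and $D/2\geq\lambda^7$, the first term has distance at most $2^{-\lambda^2}$ from uniform for large $\lambda$.

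Averaging over $v$ and $F$, we find that the distance of $E_\lambda(X)$ from uniform is at most
\[
2^{-\mu}+2^{-3k/8}+2^{1-\lambda^2}+2^{-\lambda^2}\leq2^{-2\lambda}.\qedhere
\]
\end{proof}

\subsection{Complexity of Algorithm \ref{alg}}

The field $\LL$ has $O(n)$ elements, so $\gamma$ is found by exhaustive search. The other fields have degree polynomial in $\lambda$. As $\lambda\leq n$, the numbers $R$, $A$, $\mu$, $b$ and $J$ are all polynomial in $n$. Computing $Y(x)$ takes a polynomial number of operations in $\LL$. The $J$ rows and the seed are computed in polynomial time by Lemma~\ref{lem:trevisan} and Theorem~\ref{thm:seed}, and $H_\xi(x)$ is one more polynomial evaluation. So Algorithm~\ref{alg} runs in time polynomial in $n$. Note that the subspace $U$ occurs only in the analysis.

\subsection{Output length}

The error in Theorem~\ref{thm:base} is much smaller than $2^{-\lambda}$. This allows us to use the output as a seed for the same source, following \cite{GR08,Sha08}.

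\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the maps $T'_y\colon\F^n\to\F^m$ of Corollary~\ref{cor:all} with $\delta=\varepsilon/2$, and put
\[
\lambda=\max\{\lambda_0,\,d',\,\lceil\log(2n/\varepsilon)\rceil\}=O(\log^3(n/\varepsilon)).
\]
Since $\log(n/\varepsilon)\geq2$, we can choose the absolute constant $C$ so that $\log^C(n/\varepsilon)\geq\lambda^{58}$. Let $E'(x)$ consist of the first $d'$ bits of $E_\lambda(x)$ and define
\[
\Ext(x):=T'_{E'(x)}(x).
\]
This map is computable in time polynomial in $n$.

Let $X$ be uniform on an affine subspace $S$ with $\dim S\geq m+\lambda^{58}\sqrt n$. By Corollary~\ref{cor:all}, the map $T'_y$ is surjective on $S$ for at least $(1-\delta)2^{d'}$ seeds $y$. Fix such a $y$ and a value $\zeta\in\F^m$. The event $T'_y(X)=\zeta$ has probability $2^{-m}$, and conditioned on it $X$ is uniform on an affine subspace of dimension at least $\lambda^{58}\sqrt n$. So Theorem~\ref{thm:base} gives
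\[
\Pr\big[E'(X)=y,\ T'_y(X)=\zeta\big]\geq2^{-m}\big(2^{-d'}-2^{-2\lambda}\big).
\]
Summing over these $y$, we get $\Pr[\Ext(X)=\zeta]\geq2^{-m}(1-\delta-2^{d'-2\lambda})$ for every $\zeta$. Hence the distance of $\Ext(X)$ from uniform is at most $\delta+2^{-\lambda}\leq\varepsilon$.
\end{proof}

\section{A consequence and smaller dimensions}\label{sec:other}

A \textbf{parity decision tree} computes a function on $\F^n$ by adaptively querying linear forms. Small error in Theorem~\ref{thm:main} translates into small correlation with such trees.

\begin{corollary}
For every fixed $0<\delta<1/2$, there is an explicit function $f\colon\F^n\to\F$ such that every parity decision tree with at most $2^{n-n^{1/2+\delta}}$ leaves agrees with $f$ on at most a fraction $1/2+2^{-n^{\Omega(\delta)}}$ of the inputs, for all large $n$.
\end{corollary}
\begin{proof}
Put $k=n^{1/2+\delta}/2$. By Theorem~\ref{thm:main}, there is an explicit $(k,\varepsilon)$-affine extractor $f$ with one output bit and $\varepsilon=2^{-n^{\Omega(\delta)}}$. The leaves of the tree partition $\F^n$ into affine subspaces. Those of dimension less than $k$ cover a fraction at most $2^{n-2k}2^{k-n}=2^{-k}$ of the inputs. On every other leaf, the agreement is at most $1/2+\varepsilon$.
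\end{proof}

We end by explaining why our method stops at $\sqrt n$.

\begin{remark}
Let $\beta\colon\F^n\times\F^n\to\F^t$ be any alternating bilinear map. Choosing vectors greedily, one finds a subspace of dimension $k$ on which $\beta$ vanishes whenever $(k-1)(t+1)<n$. So a quadratic map whose polar form is nonzero on every subspace of dimension $k$ has $t+1\geq n/(k-1)$. On the other hand, the count in Theorem~\ref{thm:split}(2) needs $t<k$. These two conditions force $k$ to be at least about $\sqrt n$.
\end{remark}

The greedy argument gives weaker restrictions for forms of higher degree. This suggests the following questions.

\begin{question}
Given $\delta>0$, can one explicitly construct $k^{1-\Omega(1)}$ polynomials of constant degree on $\F^n$, with $k=n^\delta$, that are not simultaneously of smaller degree on any subspace of dimension $k$?
\end{question}

\begin{question}
Is there an explicit affine extractor over $\F_2$ with negligible error for dimension $n^{0.49}$, or even for dimension $\log^{O(1)}n$?
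\end{question}

\appendix

\section{A moment bound}

We prove the standard estimate that was used in Lemma~\ref{lem:bins}.

\begin{lemma}\label{lem:moment}
Let $L$ be a sum of independent random variables with values in $\{0,1\}$, with mean $\nu\leq r$. For every even $h$ with $2\leq h\leq r$, we have $\EE(L-\nu)^h\leq(8hr)^{h/2}$.
\end{lemma}
\begin{proof}
For $|\theta|\leq1$, we have
\[
\EE\exp(\theta(L-\nu))\leq\exp\big(\nu(\exp(\theta)-1-\theta)\big)\leq\exp(r\theta^2).
\]
As $h$ is even, $y^h\leq h!\,\theta^{-h}\cosh(\theta y)$ for all real $y$ and $\theta\neq0$. Taking $\theta=\sqrt{h/r}$, we get
\[
\EE(L-\nu)^h\leq h^h(r/h)^{h/2}\exp(h)\leq(8hr)^{h/2}.\qedhere
\]
\end{proof}

\end{document}
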